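\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\dR}{_{\mathrm{dR}}}
\newcommand{\MT}{_{\mathrm{MT}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
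\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Cycles fixed by a single crystalline Frobenius on 1-motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ogus conjectured that a de Rham cycle fixed by almost all crystalline Frobenii is a Hodge cycle. We show that for $1$-motives over number fields, and in particular for abelian varieties, one Frobenius is enough. At a place where the Frobenius torus has the rank of the Mumford--Tate group, the smallest group over $\Qb$ that contains this torus is the whole Mumford--Tate group, unipotent radical included. Together with the recently announced proof of the Mumford--Tate conjecture, this gives Ogus' conjecture for all abelian varieties and all $1$-motives in characteristic zero. The main tool is an analogue of W\"ustholz's theorem in which an abelian subvariety of the special fibre takes the place of a period.
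\end{abstract}
\maketitle

\section{Introduction}

\subsection{The conjecture of Ogus}
The de Rham cohomology of a variety over a number field carries a crystalline Frobenius $\varphi_v$ at almost every finite place $v$. Ogus \cite{Og} called a tensor with algebraic coefficients an \emph{absolute Tate cycle} if almost every $\varphi_v$ fixes it. He predicted that on an abelian variety these are exactly the Hodge cycles. He showed that Hodge cycles are absolute Tate, and proved the converse in the case of complex multiplication.

For endomorphisms of $H^1\dR$, the converse is a theorem of Bost \cite{Bo01,Bo06}. Andreatta, Barbieri-Viale and Bertapelle \cite{ABB} extended it to morphisms of $1$-motives, and Chiarellotto, Lazda and Mazzari \cite{CLM} treated divisors on K3 surfaces. For arbitrary tensors, the closest earlier work is that of Tang \cite{Ta}. She deduced Ogus' conjecture from the Mumford--Tate conjecture for abelian varieties over $\bQ$ with connected $\ell$-adic monodromy group, and proved it for several families over other number fields. Bost's theorem requires a set of rational primes of large density. This is the obstacle to extending her argument to general number fields.

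\subsection{The main results}
Let $M=[X\to G]$ be a $1$-motive over a number field $K$, with abelian part $A$. The case $M=A$ is the one considered by Ogus. Put $V=T\dR(M)\otimes_K\Qb$, and let $G\MT(M)$ be the Mumford--Tate group of $M$. Through the de Rham--Betti comparison, $G\MT(M)$ defines a subgroup of $\GL(V)$ over $\Qb$ (Proposition~\ref{structure}).

Let $v$ be a good place of $M$, and extend it to an embedding $\Qb\to\bC_p$. The linear power of $\varphi_v$ generates an algebraic subgroup of $\GL(V)_{\bC_p}$, whose neutral component is the \emph{Frobenius torus} $T_v$. We say that $v$ has \emph{maximal rank} if $\dim T_v$ is the rank of $G\MT(M)$.

\begin{theorem}\label{main}
If $v$ has maximal rank, then $G\MT(M)$ is the smallest algebraic subgroup of $\GL(V)$ over $\Qb$ whose base change to $\bC_p$ contains $T_v$.
\end{theorem}

Thus, in any tensor construction on $V$, a $\Qb$-subspace stable under this one Frobenius is stable under $G\MT(M)$. Some hypothesis on $v$ is needed: if $M=A$ has supersingular reduction, then $T_v$ consists of scalars.

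\begin{theorem}\label{ogus}
If the Mumford--Tate conjecture holds for $A$, then the absolute Tate cycles of $M$ coincide with its Hodge cycles.
\end{theorem}

A proof of the Mumford--Tate conjecture for all abelian varieties was announced in December 2026 \cite{OAI}. Granting it, Theorem~\ref{ogus} applies to every $1$-motive over every number field, and Corollary~\ref{fg} gives Ogus' conjecture over finitely generated fields. We have not checked that proof. The Mumford--Tate conjecture serves only to supply a place of maximal rank, and Theorems~\ref{main}, \ref{every} and \ref{wust} do not depend on it. We do not reach Ogus' prediction for motives beyond those generated by $1$-motives.

\subsection{A result at every place}
When the Frobenius torus is too small, the other endomorphisms of the reduction can replace it. Let $k$ be the residue field at $v$. The algebra $\End^0(M_{\bar k})$ acts on $V\otimes\bC_p$.

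\begin{theorem}\label{every}
Let $v$ be any good place, and let $I_v$ be the group of units of $\End^0(M_{\bar k})$ that act through $G\MT(M)(\bC_p)$. Then no proper $\Qb$-subgroup of $G\MT(M)$ contains $I_v$.
\end{theorem}

\subsection{The strategy of the proofs}
These are transcendence statements about the $p$-adic periods studied in \cite{AF}. We derive them from the following linear statement, which replaces Bost's theorem.

\begin{theorem}\label{wust}
Let $B$ be an abelian variety over $\Qb$ with good reduction $B_{\bar k}$ at $v$, and let $C\subset B_{\bar k}$ be an abelian subvariety. Suppose that $\eta\in H^1\dR(B/\Qb)$ restricts to zero in $H^1_{\mathrm{cris}}(C)\otimes\bC_p$. Then $\eta$ vanishes on an abelian subvariety of $B$ whose reduction contains $C$.
\end{theorem}

The hypothesis says that $\eta$ has an analytic primitive on the tube of $C$. Since $C$ is proper and has trivial normal bundle, few congruences suffice to make a polynomial in this primitive small on the tube. The product formula then forces the polynomial to vanish to high order at the origin, and Philippon's zero estimate produces the subvariety. This follows the pattern of the method of Baker and W\"ustholz \cite{Wu}. The idea of an auxiliary function that is small, instead of one with prescribed zeros, is Waldschmidt's \cite{Wa}.

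We apply Theorem~\ref{wust} to $A\otimes_\bZ\cO_L$, where $L$ contains the eigenvalues of Frobenius. It shows that an irreducible constituent of $G\MT(A)$ has no nonzero proper Frobenius-stable subspace over $\Qb$. We then finish the pure case as Tang does, using equality of ranks and a lemma of Zarhin.

The unipotent radical is governed by one point on a semiabelian variety. We take this idea from Jossen's paper \cite{Jo} and Deligne's appendix to it. The Frobenius torus contains the $p$-adic logarithm of that point in its Lie algebra, and the $p$-adic analytic subgroup theorem applies. Logarithms are used in a similar way in \cite{ABB}.

\subsection*{Organization of the paper}
Section~\ref{s:wust} proves Theorem~\ref{wust}, and Section~\ref{s:pure} treats abelian varieties. Theorems~\ref{main} and \ref{every} are proved in Section~\ref{s:mixed}, and Theorem~\ref{ogus} in Section~\ref{s:ogus}.

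\subsection*{Notation and conventions}
We fix embeddings of $\Qb$ into $\bC$ and $\bC_p$. The second one induces the place $v$, and $\cO_v$, $\varpi$, $k$ denote the valuation ring, a uniformizer and the residue field of $K_v$. We write $V^{m,n}=V^{\otimes m}\otimes(V^\vee)^{\otimes n}$ and $\End^0=\End\otimes\bQ$.

The realizations $T_B$ (with rational coefficients) and $T\dR$ are covariant \cite[\S10]{De74}. The weight filtration is $W_\bullet$, and $\gr M=X\oplus A\oplus S$, where $S$ is the toric part. A \emph{Hodge cycle} is an element of $T_B(M)^{m,n}$ lying in $W_0\cap F^0$. Tate twists are included by adding $\bG_m$ to $M$.

A place is \emph{good} if it is unramified, $p$ is odd, and $M$ extends to a $1$-motive over $\cO_v$. After an extension of $K$ unramified at the good places, we may assume that $X$ and $S$ are split. At a good place $T\dR(M)\otimes K_v$ is the crystalline realization of $M_k$, compatibly with morphisms and Cartier duality; see \cite{AB} and \cite[\S1.3]{MP}. The Frobenius endomorphism of $M_k$ acts on it as $\pi_v=\varphi_v^{-[K_v:\bQ_p]}$.

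\numberwithin{theorem}{subsection}

\section{De Rham classes that vanish on a subvariety of the reduction}\label{s:wust}
In this section we prove Theorem~\ref{wust}. Here $v$ may be ramified, and we enlarge $K$ so that $B$, $\eta$ and all abelian subvarieties of $B$ are defined over $K$, and $C$ is defined over $k$.

\subsection{The vector extension and the zero estimate}\label{setup}
Let $B'$ be the largest abelian subvariety of $B$ on which $\eta$ vanishes. Then $\eta$ comes from a class on $B/B'$. That class vanishes on the image of $C$, because a surjection of abelian varieties is injective on $H^1$. Replacing $B$ by $B/B'$, it suffices to derive a contradiction from the assumption
\begin{equation}\tag{$*$}
C\neq0,\text{ and $\eta$ vanishes on no nonzero abelian subvariety of }B_{\Qb}.
\end{equation}
Put $g=\dim B$ and $c=\dim C$. Since $\eta\ne0$, we have $1\le c<g$.

By \cite[Ch.~I, \S4]{MM}, the class $\eta$ corresponds to an extension of commutative groups
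$$0\to\bG_a\to E\to B\to0$$
together with a hyperplane $\fh\subset\Lie E$ complementary to $\Lie\bG_a$. The translates of $\fh$ define an integrable connection on the $\bG_a$-torsor $E$, and $\eta$ is the class of this torsor with connection.

Let $\cL$ be a line bundle on the abelian scheme extending $B$, ample on $B$. The map $E\to B$ is affine. So, after replacing $\cL$ by a power, there are sections $x_0,\dots,x_n$ of its pullback to $E$ that give an immersion $E\subset\bP^n_K$. We may assume that $x_0(0)\neq0$.

From now on $c_1,c_2,\dots$ are positive constants that depend only on these data.

\begin{theorem}[{Philippon \cite[Thm.~2.1]{Ph}}]\label{philippon}
Let $f$ be a form of degree $D\geq1$ that is not identically zero on $E$. Suppose that its derivatives along $\fh$ of order at most $(g+1)T$ vanish at $0$. Then there is a connected algebraic subgroup $E'\subsetneq E_\bC$ such that
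$$T^{\dim\fh_\bC/(\fh_\bC\cap\Lie E')}\le c_1D^{\dim E_\bC/E'}.$$
\end{theorem}

\begin{corollary}\label{zero}
Under the hypotheses of Theorem~\ref{philippon} and $(*)$, we have $T\le c_2D^{1+1/g}$.
\end{corollary}

\begin{proof}
If $\Lie E'\not\subset\fh_\bC$, the two exponents are equal and positive, so $T=O(D)$. If $\Lie E'\subset\fh_\bC$, then $E'\cap\bG_a=0$. In that case $E'$ is a horizontal section of $E$ over an abelian subvariety of $B_\bC$. This subvariety is defined over $\Qb$ and $\eta$ vanishes on it, so $E'=0$ by $(*)$. The inequality then reads $T^g\le c_1D^{g+1}$.
\end{proof}

\subsection{An estimate on the tube}
Let $]C[$ be the tube of $C$ in the rigid space attached to $B_{K_v}$. Its de Rham cohomology is the rigid cohomology of $C$. Since $C$ is smooth and proper, this is functorially $H^*_{\mathrm{cris}}(C)\otimes K_v$ \cite[Prop.~1.9]{Be}. Hence $\eta$ vanishes on $]C[$, and $E$ has an analytic horizontal section $s$ over $]C[$. Adding a constant, we may assume that $s(0)=0$.

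Cover $C$ by finitely many affine opens of the formal abelian scheme, each with a trivialization of $\cL$ and with \'etale coordinates $z_1,\dots,z_c,t_1,\dots,t_{g-c}$ in which $C$ is given by $\varpi=t=0$. In such a chart let $\Spf R$ be the locus $t=0$. The completion along $C$ is $R[[t]]$, and the tube is the product of the generic fibre of $\Spf R$ with the open polydisc $|t|<1$.

Put $u=t/\varpi$. The formal schemes $\Spf R\langle u\rangle$ glue to the dilatation $\mathfrak T$ along $C$. Its special fibre is an affine bundle over $C$, with fibre coordinates $u$, modelled on the normal bundle of $C$ in $B_k$. Let $\cP_m$ be the sheaf on $C$ of functions on this bundle of degree at most $m$ in $u$. The normal bundle of an abelian subvariety is trivial, so $\cP_m$ is a successive extension of at most $(m+1)^{g-c}$ copies of $\cO_C$. Therefore
\begin{equation}\label{h0}
\dim_kH^0(C,\cL^{D}\otimes\cP_m)\le c_3D^c(m+1)^{g-c}.
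\end{equation}

The sections $s^*x_i$ are bounded on the affinoid $|t|\le|\varpi|^{1/2}$ of each chart. Fix an integer $a$ such that all the $\varpi^as^*x_i$ have norm at most $1$ there. For a form $f\in\bZ[x_0,\dots,x_n]$ of degree $D$, put
$$\tilde f=\varpi^{aD}s^*f\in H^0(\mathfrak T,\cL^{D}).$$
Let $\|f\|$ be the largest absolute value of a coefficient of $f$.

\begin{lemma}\label{small}
For all $D,N\ge1$ there is a form $f$ of degree $D$ with integer coefficients, not identically zero on $E$, such that
$$\tilde f\equiv0\pmod{\varpi^N},\qquad \log\|f\|\le c_4\,D^{c-g-1}N^{g-c+1}.$$
\end{lemma}

\begin{proof}
Since $\dim E=g+1$, there are $r\ge D^{g+1}/(g+1)!$ monomials of degree $D$ that are linearly independent on $E$. Let $\Lambda_0\cong\bZ^r$ be their span, and let $\Lambda_j$ be the subgroup of those $f$ for which $\varpi^j$ divides $\tilde f$.

In a chart write $\tilde f=\sum_\nu h_\nu u^\nu$ with $h_\nu\in R$. The norm of $\tilde f$ on $|u|\le|\varpi|^{-1/2}$ is at most $1$, so $\|h_\nu\|\le|\varpi|^{|\nu|/2}$. If $f\in\Lambda_j$, the reduction of $\varpi^{-j}\tilde f$ modulo $\varpi$ therefore has degree at most $2j$ in $u$. This gives an injection
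$$\Lambda_j/\Lambda_{j+1}\hookrightarrow H^0(C,\cL^{D}\otimes\cP_{2j}).$$
By \eqref{h0} we get $\log[\Lambda_0:\Lambda_N]\le c_5D^cN^{g-c+1}$. By Minkowski's theorem, $\Lambda_N$ contains a nonzero $f$ with $\|f\|\le[\Lambda_0:\Lambda_N]^{1/r}$.
\end{proof}

\subsection{The proof of Theorem~\ref{wust}}
Assume $(*)$. For large $D$ put
$$T=\lceil D^{1+1/g}\log D\rceil,\qquad N=\lceil T(\log D)^2\rceil,$$
and take $f$ from Lemma~\ref{small}. We have $c-g-1+(g-c)(1+1/g)=-c/g$. Since $c\geq1$, it follows that
$$\log\|f\|\le N\,D^{-c/g}(\log D)^{O(1)}=o(N).$$
Let $\partial_1,\dots,\partial_g$ be a $K$-basis of $\fh$, viewed as invariant derivations on $E$. For $|\tau|\le(g+1)T$ put
$$\xi_\tau=\partial^\tau(f/x_0^D)(0)\in K.$$

The section $s$ is horizontal and $s(0)=0$. Hence, on a fixed small polydisc in $\fh\otimes K_v$, the exponential map of $E$ takes values in the image under $s$ of the generic fibre of $\mathfrak T$. After shrinking the polydisc, $|x_0|$ is constant on it. Cauchy's inequality gives
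$$\log|\xi_\tau|_v\le-c_6N+c_7T.$$

For a lower bound, choose generators of the coordinate ring of an affine neighbourhood of $0$ in $E$, including the $x_i/x_0$. Each $\partial_j$ sends each generator to a fixed polynomial in the generators. By the Leibniz rule, $\xi_\tau$ has a denominator at most $c_8^{T}$, and all its complex conjugates have absolute value at most $\|f\|\,T^{c_9T}$. If $\xi_\tau\ne0$, the product formula gives
$$\log|\xi_\tau|_v\ge-c_{10}(\log\|f\|+T\log T)=-o(N).$$

For large $D$ the two bounds are incompatible, so every $\xi_\tau$ is zero. Corollary~\ref{zero} now gives $T\le c_2D^{1+1/g}$, which contradicts the choice of $T$.\qed

\section{Frobenius tori and the Mumford--Tate group of an abelian variety}\label{s:pure}
In this section $M=A$. By Deligne \cite{De82}, Hodge cycles have algebraic de Rham components, so $G\MT(A)$ is a connected reductive subgroup of $\GL(V)$ over $\Qb$. Its centralizer in $\End(V)$ is $\End(A_{\Qb})\otimes\Qb$. By Ogus \cite[Thm.~4.14]{Og} and Blasius \cite{Bl}, a power of $\pi_v$ lies in $G\MT(A)(\bC_p)$.

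\subsection{Endomorphisms with algebraic coefficients}
We first extend Theorem~\ref{wust} to subspaces that are cut out with algebraic coefficients, such as the eigenspaces of Frobenius.

\begin{proposition}\label{image}
Let $\psi\in\End(A_{\bar k})\otimes\Qb$. The smallest $\Qb$-subspace $U\subset V$ such that $U\otimes\bC_p$ contains $\im\psi$ is stable under $G\MT(A)$.
\end{proposition}

\begin{proof}
After scaling, $\psi$ lies in $\End(A_{\bar k})\otimes\cO_L$ for a number field $L\subset\Qb$. Let $B=A\otimes_\bZ\cO_L$. Then $\psi$ is an endomorphism of $B_{\bar k}$; let $C$ be its image. The inclusion $L\subset\Qb$ gives a surjection
$$\sigma:T\dR(B_{\Qb})=V\otimes_\bQ L\longrightarrow V.$$
It commutes with $G\MT(A)$ and with $\psi$, so it maps the crystalline realization of $C$ onto $\im\psi$.

Let $\lambda\in V^\vee$ vanish on $U$. The class $\lambda\circ\sigma\in H^1\dR(B/\Qb)$ vanishes on $C$. By Theorem~\ref{wust}, it vanishes on an abelian subvariety $B'$ whose reduction contains $C$. The $\Qb$-subspace $U_\lambda=\sigma(T\dR(B'))$ is stable under $G\MT(A)$, and $U\subset U_\lambda\subset\ker\lambda$. Hence $U=\bigcap_\lambda U_\lambda$ is stable.
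\end{proof}

\subsection{Tori of maximal rank}

\begin{theorem}\label{pure}
Suppose that $\gamma\in\End^0(A_{\bar k})^\times$ generates a Zariski dense subgroup of a maximal torus of $G\MT(A)_{\bC_p}$. Then the smallest $\Qb$-subgroup $H\subset\GL(V)$ with $\gamma\in H(\bC_p)$ is $G\MT(A)$.
\end{theorem}

\begin{proof}
The maximal torus lies in $H^\circ_{\bC_p}$. So $H$ is connected, is contained in $G\MT(A)$, and has the same rank.

Write $V=\bigoplus V_i$ as a sum of irreducible representations of $G\MT(A)$. The projectors $e_i$ lie in $\End(A_{\Qb})\otimes\Qb$. Each $V_i$ is minuscule \cite[\S3]{Se}, so its weights have multiplicity one. Distinct weights take distinct values at $\gamma$. Thus the eigenvalues of $\gamma$ on $V_i\otimes\bC_p$ are distinct algebraic numbers.

Let $U\subset V_i$ be an $H$-stable subspace. Then $U\otimes\bC_p$ is a sum of eigenlines of $\gamma$, so it is the image of $F(\gamma)e_i$ for some $F\in\Qb[x]$. By Proposition~\ref{image}, $U$ is stable under $G\MT(A)$. Hence each $V_i$ is irreducible under $H$. In particular $H$ has a faithful semisimple representation and is reductive.

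If $V_i$ and $V_j$ are isomorphic under $H$, they have the same weights, so they are isomorphic under $G\MT(A)$. The two groups therefore have the same centralizer in $\End(V)$. By Zarhin's lemma (see \cite[\S3.2]{Ta}), nested connected reductive subgroups of $\GL(V)$ with the same rank and the same centralizer are equal.
\end{proof}

\section{The main theorem for $1$-motives and its proof}\label{s:mixed}
Let $P=G\MT(M)$ and $\fp=\Lie P$. The group $P$ is connected and preserves $W_\bullet$, and its image $\gr P$ on the associated graded is $G\MT(\gr M)$. In a tensor construction, the $P$-stable rational subspaces are the mixed Hodge substructures, and the $P$-invariants are the Hodge cycles \cite{An}. If $A\neq0$, then $\gr P$ projects isomorphically onto $G\MT(A)$ and acts on $\gr_{-2}$ through the multiplier of a polarization. If $A=0$, then $\gr P$ is a torus. In both cases Theorem~\ref{pure} holds for $\gr M$.

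We assume $G\neq0$, since otherwise there is nothing to prove. We describe $P$ by an auxiliary $1$-motive in \S\ref{ss:aux} and bring in Frobenius in \S\ref{ss:log}.

\subsection{The unipotent radical}\label{ss:aux}
The following constructions apply in every realization, which we denote by $V$ for the moment. Let $w$ be the endomorphism of $\gr V$ that is multiplication by $i$ on $\gr_iV$. It is the derivative of the weight cocharacter. Put
$$\fn=\{Y\in W_0\End(V):\ \gr Y\text{ is a multiple of }w\}.$$
Call $\delta\in\fn$ a \emph{grading} if $\gr\delta=w$. A grading is semisimple, and its eigenspaces split $W_\bullet$.

Two subspaces of $\End(V)$ come from $1$-motives. The space $\Hom(\gr_0V,V)$ is the realization of $X^\vee\otimes M$, and $\Hom(V,W_{-2}V)$ is the realization of $X_*(S)\otimes M^\vee$, where $M^\vee$ is the Cartier dual. The lattices of these $1$-motives are $\End(X)$ and $\End(X_*(S))$. Pull their sum back along
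$$\bZ\to\End(X)\oplus\End(X_*(S)),\qquad 1\mapsto(\mathrm{id},-\mathrm{id}).$$
We obtain a $1$-motive $N=[\bZ\xrightarrow{\,u\,}J]$ over $K$, for which every good place of $M$ is good.

An element of the realization of $N$ has two components $y_1,y_2\in\End(V)$ and an image $y_0$ in the scalars $\gr_0$. Define
$$\beta(y)=y_1+y_2-y_0\cdot\mathrm{id}.$$
Then $\gr\beta(y)=y_0w$, so $\beta$ takes values in $\fn$. It is a morphism of mixed Hodge structures, is defined over $K$ in the de Rham realization, and commutes with Frobenius.

Let $J'$ be the neutral component of the Zariski closure of $u(\bZ)$, and choose $d\geq1$ with $u(d)\in J'$. Put $N'=[d\bZ\to J']$, and let $\fm\subset\fn$ be the image under $\beta$ of the realization of $N'$.

\begin{proposition}\label{structure}
We have $\fp\cap\fn=\fm$. For any grading $\delta\in\fm$,
$$\fp=\fu\oplus\fp_\delta,$$
where $\fu=\fm\cap W_{-1}\End(V)$, and $\fp_\delta$ is the copy of $\Lie\gr P$ defined by the splitting attached to $\delta$. In the de Rham realization, $P$ is defined over $\Qb$.
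\end{proposition}

\begin{proof}
We start in the Betti realization. Since $w\in\Lie\gr P$, the algebra $\fp$ contains a grading $\delta_0$.

Every element of $W_{-1}\End(V)$ is the sum of a map that kills $W_{-1}$ and has values in $W_{-1}$, and a map that kills $W_{-2}$ and has values in $W_{-2}$. So $\beta$ is onto $\fn$. Thus $\beta^{-1}(\fp)$ is a mixed Hodge substructure of $T_B(N)$ that surjects onto $\gr_0$. By \cite[10.1.3]{De74} it comes from a sub-$1$-motive of $N_\bC$, whose semiabelian part contains a nonzero multiple of $u(1)$ and hence contains $J'$. This shows that $\fm\subset\fp$.

Conversely, $\fm$ is a mixed Hodge substructure, so $[\fp,\fm]\subset\fm$. We have $\fn=\bQ\delta_0\oplus W_{-1}\End(V)$, and $\operatorname{ad}\delta_0$ is invertible on the second summand. As $\fm$ is not contained in that summand, $\delta_0\in\fm$. Therefore $\fm$ also contains
$$[\delta_0,\,\fp\cap W_{-1}\End(V)]=\fp\cap W_{-1}\End(V).$$
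This proves $\fp\cap\fn=\fm$.

The decomposition of $\fp$ is the decomposition into the image and the kernel of $\operatorname{ad}\delta$, and it holds over any field of coefficients. In the de Rham realization, $\fm$ and $\gr P$ are defined over $\Qb$. Taking $\delta$ over $\Qb$ gives the last assertion.
\end{proof}

\subsection{The Frobenius grading}\label{ss:log}
We return to $V=T\dR(M)\otimes\Qb$. The eigenvalues of $\pi_v$ on $\gr_iV$ are Weil numbers of weight $-i$. So exactly one grading $\delta_v$ of $V\otimes\bC_p$ commutes with $\pi_v$. It is a polynomial in $\pi_v^n$ for every $n\geq1$.

\begin{proposition}\label{grading}
The smallest $\Qb$-subspace of $\End(V)$ whose base change to $\bC_p$ contains $\delta_v$ is $\fm$.
\end{proposition}

We use the $p$-adic analytic subgroup theorem \cite{Ma,FP} in the following form. Let $Q$ be a commutative algebraic group over $\Qb$, and let $U\subset\Lie Q$ be a $\Qb$-subspace. Let $y\in Q(\Qb)$ be a point at which the $p$-adic logarithm is defined, with $0\neq\log y\in U\otimes\bC_p$. Then $y$ lies in an algebraic subgroup over $\Qb$ whose Lie algebra is contained in $U$.

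\begin{proof}
Let $[\bZ\xrightarrow{u^\natural}J^\natural]$ be the universal vector extension of $N$, so that $T\dR(N)=\Lie J^\natural$. The point $y=u^\natural(1)$ is integral at $v$, so $\ell=\log y$ is defined. Its image in $\gr_0$ is nonzero.

The universal extension is crystalline \cite{AB}. In particular, the Frobenius endomorphism of $N_k$ lifts to an endomorphism of the $p$-adic completion of $[\bZ\to J^\natural]$ with differential $\pi_v$. This lift is the identity on $\bZ$, so it fixes $y$, and $\pi_v\ell=\ell$; compare \cite{ABB}. Hence $\beta(\ell)$ is a nonzero multiple of $\delta_v$.

Let $[d\bZ\to J'^\natural]$ be the universal extension of $N'$, and let $y'\in J'^\natural$ be the image of $d$. The natural map $J'^\natural\to J^\natural$ sends $y'$ to $dy$. So $\ell\in T\dR(N')\otimes\bC_p$, and $\delta_v\in\fm\otimes\bC_p$.

We claim that $y'$ lies in no proper algebraic subgroup of $J'^\natural$. A subgroup containing $y'$ surjects onto $J'$, so the quotient by it is a vector group. It suffices to show that a homomorphism $\lambda:J'^\natural\to\bG_a$ with $\lambda(y')=0$ is zero. Such a $\lambda$ splits the pushout of the universal extension along the restriction of $\lambda$ to the vector part. By universality this restriction is zero. So $\lambda$ factors through the semiabelian variety $J'$, and $\lambda=0$.

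Now let $U\subset\End(V)$ be a $\Qb$-subspace with $\delta_v\in U\otimes\bC_p$. Then $\ell\in\beta^{-1}(U)\otimes\bC_p$. By the analytic subgroup theorem, $y$ lies in a subgroup whose Lie algebra is contained in $\beta^{-1}(U)$. By the claim, this subgroup contains the image of $J'^\natural$. Hence $\fm\subset U$.
\end{proof}

\subsection{The proofs of Theorem~\ref{main} and Theorem~\ref{every}}
Both theorems are special cases of the next one.

\begin{theorem}\label{mixed}
Let $v$ be a good place, and let $\gamma\in\End^0(M_{\bar k})^\times$. Suppose that $\gr\gamma$ generates a Zariski dense subgroup of a maximal torus of $(\gr P)_{\bC_p}$. Then the smallest $\Qb$-subgroup $H\subset\GL(V)$ with $\gamma\in H(\bC_p)$ is $P$.
\end{theorem}

\begin{proof}
The element $\gamma$ commutes with a power of $\pi_v$, hence with $\delta_v$. So the algebraic group $T_\gamma$ that it generates is the copy, under the splitting $\delta_v$, of a maximal torus of $\gr P$. In particular $H$ is connected. By Propositions~\ref{grading} and \ref{structure},
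$$\Lie T_\gamma\subset\fp_{\delta_v}\subset\fp\otimes\bC_p.$$
Therefore $H\subset P$.

The weight cocharacter is central in the connected reductive group $\gr P$, so it factors through every maximal torus. Hence $\delta_v\in\Lie T_\gamma$, and Proposition~\ref{grading} gives $\fu\subset\fm\subset\Lie H$. By Theorem~\ref{pure}, $\gr H=\gr P$. Thus $\Lie H=\fp$, and $H=P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take for $\gamma$ a power of $\pi_v$ that generates a Zariski dense subgroup of $T_v$. The torus $T_v$ maps isomorphically onto a subtorus of $\gr P$, which is maximal by hypothesis. So Theorem~\ref{mixed} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{every}]
If $A=0$, then $v$ has maximal rank and Theorem~\ref{mixed} applies to $\pi_v$. Suppose $A\neq0$. Kisin, Madapusi Pera and Shin \cite[Thm.~6]{KMS} proved that the self-quasi-isogenies of $A_{\bar k}$ that fix the realizations of all Hodge cycles form a reductive $\bQ$-group with the same rank as $G\MT(A)$. A maximal torus of this group has a rational point generating a Zariski dense subgroup.

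Extend this point to $\gr M_{\bar k}$, by the identity on $X$ and by its multiplier on $S$. Since $G(\bar k)$ is torsion, $M_{\bar k}$ is isogenous to $\gr M_{\bar k}$. We obtain an element $\gamma$ to which Theorem~\ref{mixed} applies. It lies in $I_v$ and in no proper $\Qb$-subgroup of $P$.
\end{proof}

\section{Absolute Tate cycles}\label{s:ogus}

\subsection{Number fields}
An absolute Tate cycle of $M$ is an element of $T\dR(M_L)^{m,n}$, for some finite extension $L/K$, that is fixed by $\varphi_v$ for almost all places $v$ of $L$. The notion is unchanged if $L$ is enlarged.

\begin{lemma}\label{hodge}
Every Hodge cycle of $M$ is an absolute Tate cycle.
\end{lemma}

\begin{proof}
Fix a grading $\delta\in\fm$ defined over $K$. Its kernel on $V^{m,n}$ lies in $W_0$ and projects isomorphically onto $\gr_0V^{m,n}$. A Hodge cycle $h$ is killed by $\fm\subset\fp$, so it is the lift of $\gr_0h$ to this kernel.

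Now $\gr_0h$ is a sum of Hodge cycles in Tate twists of tensor powers of the realization of $A$. By \cite{De82} and \cite[Thm.~4.14]{Og}, it is algebraic and absolute Tate. Hence $h$ is algebraic. Since $\fm$ is stable under $\varphi_v$, the tensor $\varphi_vh$ is also killed by $\fm$. For almost all $v$ it has the same image as $h$ in $\gr_0$, so it equals $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ogus}]
After a finite extension of $K$, the $\ell$-adic monodromy group of $A$ is connected. By a theorem of Serre, the Frobenius elements at a set of places of density one then generate maximal tori of this group; see \cite[\S3.1]{Ta}. The $\ell$-adic Frobenius and $\pi_v$ have the same characteristic polynomial. So the Mumford--Tate conjecture for $A$ gives infinitely many good places of maximal rank.

Let $s$ be an absolute Tate cycle. At one of these places it is fixed by a power of $\pi_v$, hence by $T_v$. Its stabilizer is defined over $\Qb$, so $P$ fixes $s$ by Theorem~\ref{main}.

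Let $h_1,\dots,h_r$ be a $\bQ$-basis of the Hodge cycles in $T_B(M)^{m,n}$. By Lemma~\ref{hodge} they are algebraic. So $s=\sum a_ih_i$, where $s$, the $h_i$ and the $a_i$ are defined over one Galois number field $L$. For almost all places $v$ of $L$, the semilinear map $\varphi_v$ fixes $s$ and every $h_i$. Hence the Frobenius element of $v$ in $\operatorname{Gal}(L/\bQ)$ fixes every $a_i$. By the Chebotarev density theorem $a_i\in\bQ$, so $s$ is a Hodge cycle. The converse is Lemma~\ref{hodge}.
\end{proof}

\subsection{Finitely generated fields}
Ogus also works over finitely generated bases. Let $R$ be a smooth integral $\bZ$-algebra, and let $\mathcal M$ be a $1$-motive over $R$. An element $s\in T\dR(\mathcal M)^{m,n}$ is \emph{absolute Tate} if its pullback to every point of $\Spec R$ with values in the Witt vectors of a finite field is fixed by Frobenius.

\begin{corollary}\label{fg}
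Assume the Mumford--Tate conjecture for abelian varieties over number fields. Then an absolute Tate element of $T\dR(\mathcal M)^{m,n}$ is a Hodge cycle at every complex point of $\Spec R$.
\end{corollary}

\begin{proof}
At each $\Qb$-point, $s$ specializes to an absolute Tate cycle, which is a Hodge cycle by Theorem~\ref{ogus}. These points are dense in the complex topology. So the coordinates of $s$ in a local Betti basis are holomorphic functions that are rational on a dense set. They are therefore real everywhere, hence locally constant and rational. The conditions $s\in W_0$ and $s\in F^0$ are closed, so they also hold everywhere.
\end{proof}

\end{document}
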